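\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\IR{{\mathbb R}}
\def\mF{\mathcal{F}}
\def\mS{\mathcal{S}}
\def\mM{\mathcal{M}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}[section]

\title{Solutions of convex elliptic equations in the plane have third derivatives in $L^{17}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider planar solutions of a convex, uniformly elliptic equation
\[ F(D^2u)=g, \]
with no smoothness assumed of $F$. Nirenberg's method gives third derivatives in $L^p$ for a range of $p$ which shrinks to $p=2$ as the ellipticity degenerates. Here we prove that $g\in W^{1,p}$ implies $u\in W^{3,p}_{loc}$, with a uniform estimate, whenever $2<p<p_*$. The constant $p_*=17.0019\ldots$ is explicit and does not depend on the ellipticity. The result fails at $p=p_*$ for a Bellman equation with three operators. When $g=0$, any other finite power of the third derivatives is locally integrable off a discrete set.
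\end{abstract}

\section{Introduction}
\subsection{Nirenberg's theorem and the $L^p$ problem for third derivatives.}
Let $F$ be a convex function of symmetric $2\times2$ matrices, uniformly elliptic with ratio $K$. The basic examples are the Bellman operators $F(M)=\max_j\operatorname{tr}(A_jM)$ of stochastic control. By the theorems of Nirenberg \cite{N}, Evans \cite{E} and Krylov \cite{K}, solutions of $F(D^2u)=0$ have H\"older continuous second derivatives. The optimal regularity for nonsmooth convex $F$ is a long standing problem, see the discussion in \cite{FR}.

In the plane $u_{zz}$ is quasiregular, so third derivatives exist in $L^2$. Astala's theorem \cite{A}, applied to (\ref{qr}) below, places them in $L^p_{loc}$ for $p<2(K+1)/(K-1)$. This range disappears as $K\to\infty$. The explicit H\"older exponents of Goffi \cite{G} also depend on the ellipticity. For general autonomous Beltrami equations, sharper Sobolev estimates were asked for by Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski \cite{ACFJK2}. Huang and Zhu \cite{HZ} have since found the sharp H\"older exponent there, and note that it does not answer this question.

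None of these results uses convexity. For the maximum of two linear operators in the plane, Caffarelli, De Silva and Savin \cite{CDS} proved that third derivatives are bounded. Fern\'andez-Real \cite{FR} recently showed that this does not extend to all finite Bellman equations, by constructing homogeneous solutions whose Hessians are not Lipschitz.

We determine the integrability that convexity gives in the plane. Set
\begin{equation}\label{const}
\Lambda_*=\max_{0\le\beta\le\pi/2}\frac{\pi+\beta}{\arccos(\frac12\cos\beta)},\qquad
\alpha_*=\frac{2}{\Lambda_*-1},\qquad p_*=\frac{2}{1-\alpha_*}.
\end{equation}
The quotient equals $3$ at both endpoints. Its maximum $\Lambda_*=3.26663\ldots$ is taken near $\beta=0.5907$, and $p_*=17.0019\ldots$. The class $\mF_K$ of convex operators is defined in \S1.2.

\begin{theorem}\label{Main}
Let $K\ge1$, $F\in\mF_K$, $2<p<p_*$ and $g\in W^{1,p}(B_1)$. Every bounded viscosity solution of $F(D^2u)=g$ in the unit disk $B_1$ belongs to $W^{3,p}_{loc}(B_1)$, and
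\[
\|u\|_{W^{3,p}(B_{1/2})}\le C(K,p)\left(\|u\|_{L^\infty(B_1)}+|F(0)|+\|g\|_{W^{1,p}(B_1)}\right).
\]
\end{theorem}

The exponent $p_*$ cannot be improved, see Theorem \ref{Limit}. Concave operators are covered on replacing $u$ by $-u$.

\subsection{Notation and precise formulation.}
Let $\mS$ be the space of real symmetric $2\times2$ matrices, with $A:M=\operatorname{tr}(AM)$.

\begin{definition}
The class $\mF_K$ consists of the convex functions $F:\mS\to\IR$ all of whose subgradients $A\in\partial F(M)$ satisfy $I\le A\le KI$.
\end{definition}

Every convex uniformly elliptic operator has a positive multiple in some $\mF_K$. Put
\[
\Sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
B=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
and write $M=mI+W(w)$, where $W(w)=w_1\Sigma+w_2B$ and $w=w_1+iw_2$. Then
\[
\{F=0\}=\{m=-f(w)\},
\]
where $f$ is convex and $k$-Lipschitz, $k=(K-1)/(K+1)$. Locally uniform convergence in $\mF_K$ implies that of the corresponding functions $f$. For a given $u$, the letters $m$ and $w$ denote the components of $D^2u$.

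We measure the curvature of the equation by the Monge--Amp\`ere measure
\[
\mu_f(E)=|\partial f(E)|.
\]
It has total mass at most $\pi k^2$, and it is weakly continuous under locally uniform convergence of $f$.

We use the standard properties of planar quasiregular maps \cite[Ch.~3, 5]{AIM}. These are the Stoilow factorisation, local quasisymmetry and the chain rule for quasiconformal maps, local equicontinuity of $L^2$-bounded families of bounded distortion, and Hurwitz's theorem. We apply them to sense-reversing maps as well.

\subsection{Addressing the discontinuity of the linearised equation.}
The coefficients of the equation for $\partial_ju$ jump whenever $D^2u$ crosses an edge of $\{F=0\}$. So the linear $L^p$ theory does not apply. However, $\mu_f$ is finite, and so it has little mass on a small punctured disk. If $\mu_f=0$ the hodograph equation has coefficients depending on one variable, and we show that the third derivatives are then bounded wherever $w$ is injective. This is related to the regularity of linear laminates \cite{CKV}.

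We pass from zero curvature to small curvature by a compactness form of the approximation method of Caffarelli and Peral \cite{CP}. It follows that high powers of $|D^3u|$ can only fail to be integrable at isolated points. A second use of the same method makes the estimates uniform and admits the term $g$.

\subsection{Growth of entire solutions.}
At an isolated point we replace $F$ by its tangent cone, and we need the following auxiliary result.

\begin{theorem}\label{Liouville}
Let $F\in\mF_K$ be positively homogeneous, and let $u\in W^{3,2}_{loc}(\IR^2)$ solve $F(D^2u)=0$. If $D^2u=O(|x|^\alpha)$ at infinity for some $\alpha<\alpha_*$, then $u$ is a polynomial of degree at most two.
\end{theorem}

The proof leads to an extremal problem for convex curves in the hyperbolic plane. Its solution is an equilateral triangle.

\subsection{Limiting regimes.}
There are two cases to consider beyond the range of Theorem \ref{Main}.

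\begin{theorem}\label{Limit}\
\begin{itemize}
\item At $p=p_*$ the conclusion of Theorem \ref{Main} fails. There are positive definite $A_1,A_2,A_3$ and a $C^2$ solution of $\max_jA_j:D^2u=0$ in $\IR^2$ with $D^3u\notin L^{p_*}(B_1)$.
\item Let $F\in\mF_K$ and let $F(D^2u)=0$ in a domain $\Omega$. For each $q<\infty$ there is a closed discrete set $\mathcal Z_q\subset\Omega$ with $u\in W^{3,q}_{loc}(\Omega\setminus\mathcal Z_q)$.
\end{itemize}
\end{theorem}

\section{Proof of Theorem \ref{Main}}
In this section we assume Theorem \ref{Liouville}, which is proved independently in \S3 and \S4.

\subsection{The linearised equation and the hodograph.}
If $I\le A\le KI$, then diagonalising $A$ gives $|M|^2\le K((A:M)^2-2\det M)$. Since $\det D^2v$ is a divergence, we obtain the classical inequality
\begin{equation}\label{cacc}
\int\phi^2|D^2v|^2\le C(K)\int\left(|D\phi|^2|Dv|^2+\phi^2|A:D^2v|^2\right)
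\end{equation}
for $v\in W^{2,2}_{loc}$, test functions $\phi$, and measurable $A$ with these bounds.

\begin{lemma}\label{lin}
Let $u\in W^{3,2}_{loc}$ solve $F(D^2u)=g$ almost everywhere. For almost every $x$ and every $A\in\partial F(D^2u(x))$,
\[ A:D^2\partial_ju(x)=\partial_jg(x),\qquad j=1,2. \]
If $g=0$, then $\overline w$ is quasiregular, with distortion depending only on $K$.
\end{lemma}
\noindent{\bf Proof.} The function $y\mapsto g(y)-g(x)-A:(D^2u(y)-D^2u(x))$ is non-negative and vanishes at $x$. Its approximate derivative is therefore zero at any $x$ where $g$ and $D^2u$ are approximately differentiable.

Next, $w=2u_{\bar z\bar z}$ and $m=2u_{z\bar z}$, so $w_z=m_{\bar z}$. If $g=0$ then $m=-f(w)$, and $2|m_{\bar z}|=|Dm|\le k(|w_z|+|w_{\bar z}|)$. Thus
\begin{equation}\label{qr}
|w_z|\le\frac{k}{2-k}\,|w_{\bar z}|.
\end{equation}
\hfill$\Box$

\medskip
Suppose $g=0$ and $w$ is injective on an open set. Let $(y_1,y_2)$ be bi-Lipschitz coordinates on its image. The inverse $x(y)$ lies in $W^{1,2}_{loc}$, and
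\[ D^2u(x(y))=H(y):=W(w)-f(w)I. \]
The chain rule and the symmetry of $D^3u$ give the linear system
\begin{equation}\label{hodo}
H_{y_1}x_{y_2}=H_{y_2}x_{y_1}.
\end{equation}

\subsection{Convergence of third derivatives.}
For a square $Q$ of side $\ell(Q)$, let $tQ$ be the concentric square of side $t\ell(Q)$. Put
\[
a(Q)=\Big(\frac1{|3Q|}\int_{3Q}|D^3u|^2\Big)^{1/2},\qquad
b(Q)=\Big(\frac1{|3Q|}\int_{3Q}|Dg|^2\Big)^{1/2}.
\]
Let $Q_0$ be the unit square centred at $0$. We call $(F,u,g)$ \emph{normalised} if $F\in\mF_K$, $F(D^2u)=g$ in $3Q_0$, $a(Q_0)=1$, and $u,Du,D^2u,g$ have mean zero on $3Q_0$.

Any square $Q$ with $a(Q)>0$ and centre $x_Q$ gives a normalised triple. Put $\rho=\ell a(Q)$, where $\ell=\ell(Q)$, and
\begin{gather*}
\tilde u(x)=\frac{(u-P)(x_Q+\ell x)}{\ell^2\rho},\qquad
\tilde g(x)=\frac{g(x_Q+\ell x)-g_0}{\rho},\\
\tilde F(M)=\frac{F(D^2P+\rho M)-g_0}{\rho},
\end{gather*}
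for a suitable quadratic polynomial $P$ and constant $g_0$. For this triple $b(Q_0)$ equals the original $b(Q)/a(Q)$.

\begin{lemma}\label{compact}
Let $(F_i,u_i,g_i)$ be normalised, with $\|Dg_i\|_{L^2(3Q_0)}\to0$. Along a subsequence, $F_i\to F\in\mF_K$ locally uniformly and $u_i\to u$ strongly in $W^{3,2}_{loc}(3Q_0)$, where $F(D^2u)=0$.
\end{lemma}
\noindent{\bf Proof.} By Poincar\'e's inequality, $u_i$ is bounded in $W^{3,2}$ and $g_i\to0$ in $L^2$. The equation then bounds $F_i(0)$. So we may assume that $F_i\to F$, that $u_i\to u$ weakly in $W^{3,2}$, and that $D^2u_i\to D^2u$ in $L^2$ and almost everywhere. Then $F(D^2u)=0$.

Choose measurable $A_i\in\partial F_i(D^2u_i)$. For almost every $x$, each limit point of $A_i(x)$ lies in $\partial F(D^2u(x))$. Lemma \ref{lin} and dominated convergence give
\[
A_i:D^2\partial_j(u_i-u)=\partial_jg_i-A_i:D^2\partial_ju\to0\quad\mbox{in }L^2.
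\]
Now apply (\ref{cacc}) to $\partial_j(u_i-u)$. \hfill$\Box$

\subsection{A stopping time argument.}
Let $\mM$ be the maximal operator over squares. Let $E_\lambda(Q)$ be the union of the dyadic subsquares $Q'\subset Q$ with $a(Q')>\lambda a(Q)$. The weak type inequality gives an absolute constant $\lambda_0\ge4$ with $|E_{\lambda_0}(Q)|\le|Q|/2$. We say $Q$ is \emph{$(p,L)$-good} if
\begin{equation}\label{good}
|E_\lambda(Q)|\le\tfrac12(2\lambda)^{-p}|Q|\quad\mbox{for some }\lambda\in[\lambda_0,L].
\end{equation}
This property is preserved by the rescaling above. It is trivial if $a(Q)=0$.

\begin{lemma}\label{stop}
Let $p>2$, $\delta>0$ and $L\ge\lambda_0$. Suppose every dyadic subsquare $Q\subseteq Q_1$ with $b(Q)\le\delta a(Q)$ is $(p,L)$-good. Then
\[
\int_{Q_1}|D^3u|^p\le C(p,\delta,L)\Big(|Q_1|\,a(Q_1)^p+\int_{3Q_1}|Dg|^p\Big).
\]
\end{lemma}
\noindent{\bf Proof.} Assign to $Q$ a value $\lambda$ satisfying (\ref{good}) if $b(Q)\le\delta a(Q)$, and the value $\lambda_0$ otherwise. The successors of $Q$ are the maximal dyadic subsquares $Q'$ with $a(Q')>\lambda a(Q)$. Comparing with the dyadic parent of $Q'$ shows that $a(Q')\le2\lambda a(Q)$.

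Start from $Q_1$, and let $S_n$ be the sum of $|Q|a(Q)^p$ over the $n$th generation. Then
\[
S_{n+1}\le\tfrac12S_n+(2\lambda_0/\delta)^p\sum_{{\rm generation}\ n}|Q|\,b(Q)^p.
\]
The sets $Q\setminus E_\lambda(Q)$, taken over all generations, are disjoint and cover almost all of $Q_1$. Each has measure at least $|Q|/2$. On such a set, almost everywhere,
\[ |D^3u|\le La(Q),\qquad b(Q)^2\le\mM(|Dg|^2\chi_{3Q_1}). \]
Hence $\int_{Q_1}|D^3u|^p\le L^p\sum_nS_n$. The maximal theorem in $L^{p/2}$ bounds the sum of all the terms $|Q|b(Q)^p$ by $C\int_{3Q_1}|Dg|^p$. Summing the recursion proves the lemma. \hfill$\Box$

\begin{lemma}\label{open}
Let $p>2$, and suppose the limit in Lemma \ref{compact} has $D^3u\in L^p(2Q_0)$. Then there is an $L$ such that $Q_0$ is $(p,L)$-good for all large $i$ in the subsequence.
\end{lemma}
\noindent{\bf Proof.} We have $a(Q')\le1/\ell(Q')$. So for $\lambda\ge4$, the squares forming $E_\lambda(Q_0)$ satisfy $3Q'\subset2Q_0$. Thus $E_\lambda(Q_0)$ is contained in
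\[
\left\{\mM(|D^3u|^2\chi_{2Q_0})>\lambda^2/4\right\}\cup
\left\{\mM(|D^3u_i-D^3u|^2\chi_{2Q_0})>\lambda^2/4\right\}.
\]
The first set has measure $o(\lambda^{-p})$, as that maximal function lies in $L^{p/2}$. Fix $\lambda\ge\lambda_0$ so that this measure is at most $\frac14(2\lambda)^{-p}$. The measure of the second set then tends to $0$ as $i\to\infty$. \hfill$\Box$

\subsection{Equations of small curvature.}
\begin{lemma}\label{cyl}
Let $u\in W^{3,2}_{loc}$ solve $F(D^2u)=0$ in a domain. If $\mu_f=0$ and $w$ is injective or constant, then $D^3u$ is locally bounded.
\end{lemma}
\noindent{\bf Proof.} We may assume $w$ is injective. The set $\partial f(\IR^2)$ contains the relative interior of its convex hull, and has zero area. So it lies in a line. In suitable orthonormal coordinates $(y_1,y_2)$ of the $w$-plane, $Df$ depends only on $y_1$. The same is then true of the coefficients in (\ref{hodo}).

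Each nontrivial linear combination of $H_{y_1}$ and $H_{y_2}$ has negative determinant, because $|Df|\le k<1$. So (\ref{hodo}) reads $x_{y_2}=Tx_{y_1}$, where $T$ ranges over a compact connected set of matrices with no real eigenvalues. For any solution of this system, $x_{y_1}\wedge x_{y_2}$ therefore has a fixed sign and is comparable to $|Dx|^2$. Thus all $W^{1,2}_{loc}$ solutions are quasiregular with uniformly bounded distortion, up to a fixed reflection.

The difference quotients $h^{-1}(x(y_1,y_2+h)-x(y_1,y_2))$ are such solutions. They have no zeros, since $x$ is injective. They converge to $x_{y_2}$ in $L^2_{loc}$, and so locally uniformly. By Hurwitz's theorem, $x_{y_2}$ either has no zeros or vanishes identically, and injectivity excludes the second case. (Difference quotients are used in this way in \cite{ACFJK1}.)

Hence $|Dx|$ is locally bounded below. As $x$ has bounded distortion, $Dw$ is locally bounded, and so is $Dm$. \hfill$\Box$

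\begin{lemma}\label{flat}
For each $q>2$ there are $\eta,C>0$, depending only on $K$ and $q$, with the following property. Let $u\in W^{3,2}_{loc}$ solve $F(D^2u)=0$ in $4Q_1$. Let $x_1$ be the centre of $Q_1$, and $\omega=\operatorname{osc}_{4Q_1}w<\infty$. If $w$ is injective on $4Q_1$ and $\mu_f(B(w(x_1),\omega/\eta))\le\eta$, then
\[
\int_{Q_1}|D^3u|^q\le C\,\omega^q\,\ell(Q_1)^{2-q}.
\]
\end{lemma}
\noindent{\bf Proof.} Apply (\ref{cacc}) to $\partial_ju$ minus an affine function. This gives $\ell(Q)a(Q)\le C_1\omega$ for each dyadic $Q\subseteq Q_1$. Also, the mean of $w$ on $3Q$ is within $\omega$ of $w(x_1)$. So the normalised triple obtained from $Q$ has $\tilde w$ injective, and
\[
\mu_{\tilde f}(B_R)\le\eta,\qquad R=(\eta^{-1}-1)/C_1.
\]
By Lemma \ref{stop} it suffices to find $\eta$ and $L$ for which all these squares are $(q,L)$-good.

If there are none, we obtain normalised triples $(F_i,u_i,0)$ with $w_i$ injective and $\mu_{f_i}(B_i)\to0$, for which $Q_0$ is not $(q,i)$-good. The limit given by Lemma \ref{compact} has $\mu_f=0$. By Hurwitz's theorem its $w$ is injective or constant. Lemmas \ref{cyl} and \ref{open} now give a contradiction. \hfill$\Box$

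\subsection{Isolated singularities.}
\begin{lemma}\label{point}
Let $u\in W^{3,2}_{loc}(\Omega)$ solve $F(D^2u)=0$, and let $x_0\in\Omega$. For each $q<\infty$, $D^3u$ is locally in $L^q$ on some punctured neighbourhood of $x_0$. If $q<p_*$, then $D^3u\in L^q$ on a full neighbourhood of $x_0$.
\end{lemma}
\noindent{\bf Proof.} We may assume that $q>2$ and that $w$ is not constant. By Lemma \ref{lin}, $D^2u$ is continuous. After translating and subtracting a quadratic, we have $x_0=0$, $D^2u(0)=0$ and $F(0)=0$.

Near $0$ we can write $\overline w=\Phi^d$, with $\Phi$ quasiconformal and $\Phi(0)=0$. For small $x\neq0$, let $Q_x$ be the square with centre $x$ and side $\theta|x|$. Quasisymmetry gives $|\Phi-\Phi(x)|\le\epsilon(\theta)|\Phi(x)|$ on $4Q_x$, where $\epsilon(\theta)\to0$ as $\theta\to0$. Fix $\theta$ so small that $w$ is injective on $4Q_x$, with oscillation at most $\eta|w(x)|/2$.

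The disk in Lemma \ref{flat} then lies in the punctured disk $B(0,2|w(x)|)\setminus\{0\}$. The $\mu_f$-measure of this set tends to $0$ with $x$. So for all small $x\neq0$,
\begin{equation}\label{whitney}
\int_{Q_x}|D^3u|^q\le C|w(x)|^q|x|^{2-q}.
\end{equation}
This proves the first assertion.

Next let $0<\alpha<\alpha_*$ and $\omega(r)=\sup_{B_r}|D^2u|$. We claim that $\omega(r)=O(r^\alpha)$. We use the familiar choice of an extremal scale, as in \cite{S}. If the claim fails, there are $r_0>0$ and $r_i\to0$ such that $r^{-\alpha}\omega(r)$ takes its maximum over $[r_i,r_0]$ at $r_i$. The functions $u(r_ix)/(r_i^2\omega(r_i))$ have Hessians $H_i$ satisfying
\[
H_i(0)=0,\qquad\sup_{B_1}|H_i|=1,\qquad\sup_{B_R}|H_i|\le R^\alpha\quad(1\le R\le r_0/r_i).
\]
They solve the equations with operators $F(\omega(r_i)M)/\omega(r_i)$. These converge to the directional derivative $F_0$ of $F$ at $0$, which is a positively homogeneous member of $\mF_K$.

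By Lemma \ref{lin}, a subsequence of $H_i$ converges locally uniformly, and weakly in $W^{1,2}_{loc}$. The limit is the Hessian of an entire solution of $F_0=0$. It is not constant, and it is $O(|x|^\alpha)$. This contradicts Theorem \ref{Liouville} and proves the claim.

A bounded number of squares $Q_x$ cover the annulus $B_{2r}\setminus B_r$. So (\ref{whitney}) bounds the integral of $|D^3u|^q$ over this annulus by $Cr^{2-q(1-\alpha)}$. If $q<p_*$, we can choose $\alpha$ to make this exponent positive, and sum over dyadic $r$. \hfill$\Box$

\subsection{The uniform estimate.}
Let $u,g,p$ be as in Theorem \ref{Main}, and let $N$ denote the sum in brackets there. As $p>2$, the function $g$ is H\"older continuous. The interior Schauder estimate for convex equations \cite[Theorems 6.6 and 8.1]{CC} gives $u\in C^2(B_1)$ and $\|u\|_{C^2(B_{7/8})}\le CN$.

The difference quotients $u^h$ satisfy equations $A^h:D^2u^h=g^h$ with $I\le A^h\le KI$. So (\ref{cacc}) gives $u\in W^{3,2}_{loc}(B_1)$ and $\|D^3u\|_{L^2(B_{3/4})}\le CN$.

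We claim there are $\delta$ and $L$, depending only on $K$ and $p$, such that every square with $b(Q)\le\delta a(Q)$ is $(p,L)$-good. If not, there are normalised triples with $\|Dg_i\|_{L^2}\to0$ for which $Q_0$ is not $(p,i)$-good. The limit in Lemma \ref{compact} has $D^3u\in L^p(2Q_0)$, by Lemma \ref{point}. This contradicts Lemma \ref{open}.

Finally, cover $B_{1/2}$ by finitely many squares $Q_1$ with $3Q_1\subset B_{3/4}$, and apply Lemma \ref{stop}. The same argument applies on any smaller disk in $B_1$. This proves Theorem \ref{Main}. \hfill$\Box$

\section{Equations on a cone; proof of Theorem \ref{Liouville}}
\subsection{A self-adjoint system.}
Let $F$ be positively homogeneous. Then $f(re^{i\varphi})=rs(\varphi)$, where $s$ is the support function of a compact convex subset of $\overline{B_k}$. In particular $s^2+s'^2\le k^2$ almost everywhere. The nonzero points of $\{F=0\}$ are
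\[
H=e^tn(\varphi),\qquad n=\frac{W(e^{i\varphi})-sI}{\sqrt{1-s^2}},\qquad\det n=-1,
\]
and $(t,\varphi)$ are locally bi-Lipschitz coordinates on the punctured $w$-plane.

The matrix $n^{-1}n'$ is traceless, so it equals $-JS$ with $S$ symmetric. This $S$ is a continuous function of $(\varphi,s,s')$. It equals $I$ when $s=s'=0$, and
\[
\det S=-\det n'=\frac{1-s^2-s'^2}{(1-s^2)^2}>0.
\]
Hence $S$ is bounded and uniformly positive definite. Equation (\ref{hodo}) becomes $Jx_\varphi=Sx_t$, and separating variables leads to
\begin{equation}\label{canon}
Jz'=\kappa Sz,\qquad z(\varphi)\in\IR^2.
\end{equation}
A nontrivial solution never vanishes. For $\kappa>0$ it turns clockwise, since $z\wedge z'=-\kappa\,z\cdot Sz$.

\begin{lemma}\label{turn}
If $\kappa>0$ and a nontrivial solution of (\ref{canon}) turns through at most $2\pi$ on $[0,2\pi]$, then $\kappa\le1/\alpha_*$.
\end{lemma}
We prove this in \S4.

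\subsection{Expansion at infinity.}
Let $u$ be as in Theorem \ref{Liouville}, and suppose $w$ is not constant. Write $\overline w=P\circ\Phi$, with $P$ entire and $\Phi$ a quasiconformal map of the plane. Both $\Phi$ and $\Phi^{-1}$ have polynomial growth, so $P$ is a polynomial, of degree $d\ge1$ say.

Near infinity $w$ is thus a $d$-sheeted covering. Its inverse $x(t,\varphi)$ is a homeomorphism of a half-cylinder $\{t>t_0\}\times\IR/2\pi d\mathbb Z$ onto a neighbourhood of infinity. We have $|x|\to\infty$ and $|x|\le Ce^{Ct}$ as $t\to\infty$.

The operator $S^{-1}J\partial_\varphi$ on periodic functions is self-adjoint in $L^2(S\,d\varphi)$ and has compact resolvent. Let $z_j$ be an orthonormal eigenbasis, with eigenvalues $\kappa_j$. Testing $Jx_\varphi=Sx_t$ against $z_j$ gives
\[
x(t,\varphi)=\sum_jc_je^{\kappa_jt}z_j(\varphi).
\]
By the growth bound, there is a largest eigenvalue $\kappa$ occurring in this sum. It is positive since $|x|\to\infty$. As $t\to\infty$, $e^{-\kappa t}x(t,\cdot)$ converges to a nontrivial solution $z$ of (\ref{canon}). The convergence holds in the graph norm of the operator, and hence is uniform.

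For large $t$ the loop $x(t,\cdot)$ has winding number $\pm1$ about the origin, and therefore so has $z$. So $z$ turns through $2\pi$ on $[0,2\pi d]$, and Lemma \ref{turn} gives $\kappa\le1/\alpha_*$. Now $|x|\le Ce^{\kappa t}$ shows that $|w|\ge c|x|^{\alpha_*}$ for large $x$, contrary to our assumption. \hfill$\Box$

\section{The variation of a convex curve; proof of Lemma \ref{turn}}
\subsection{Reduction to a control problem.}
Suppose $\kappa>1/\alpha_*$. For a fixed initial vector, the angle turned is a continuous, strictly increasing and unbounded function of $\kappa$. It also depends continuously on $S\in L^1$. We decrease $\kappa$ slightly, mollify $s$, and then increase $\kappa$ again. In this way we may assume that $s$ is smooth and $z$ turns through exactly $2\pi$, while
\[ \Lambda:=2\kappa+1>\Lambda_*. \]

The group $SL_2(\IR)$ acts on $(\mS,-\det)$ as the identity component of the Lorentz group. With $\psi'=\sqrt{\det S}$, the pair $(n,n'/\psi')$ is orthonormal, and it can be deformed to $(\Sigma,B)$. So there is a smooth $G(\varphi)\in SL_2(\IR)$ with
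\[
n=G^{-T}\Sigma G^{-1},\qquad n'=\psi'G^{-T}BG^{-1}.
\]
Differentiating the first identity shows that $G^{-1}G'=\frac12(\psi'J+l'B)$ for some function $l'$.

The matrix $A=GG^T$ satisfies $A:n=A:n'=0$. It is therefore a positive multiple of $I+W(\zeta)$, where $\zeta=(s+is')e^{i\varphi}$. Hence $2l'\psi'=A':n'$ has the sign of $s+s''$, so $l'\ge0$.

Deforming $s$ to $0$ deforms $G$ to $\pm e^{\varphi J/2}$. Thus $G(2\pi)=-G(0)$, and $G^{-1}z_0$ turns clockwise through $\pi$ for each constant vector $z_0\ne0$. It follows that $v=G^{-1}z$ turns clockwise through $3\pi$. By (\ref{canon}),
\[ v'=-\tfrac12(\Lambda\psi'J+l'B)v. \]
We take $\tau=\psi+l\in[0,T]$ as parameter and put $c=d\psi/d\tau$. We replace $G$ by $G(0)^{-1}G$, and let $\chi$ be $\pi$ plus twice the clockwise argument of $v$. Then
\begin{align}
G'&=\tfrac12G\,(cJ+(1-c)B),& G(0)&=I,\quad G(T)=-I,\label{G}\\
\chi'&=\Lambda c-(1-c)\cos\chi,& \chi(T)&-\chi(0)=6\pi.\label{chi}
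\end{align}

Call a measurable $c:[0,T]\to[0,1]$ \emph{closed} if (\ref{G}) holds and each $G^{-1}z_0$ turns clockwise through $\pi$. The curve $A=GG^T$ then lies in the hyperbolic plane $\{A>0,\ \det A=1\}$. It moves with speed $1-c$, while its normal $n=G^{-T}\Sigma G^{-1}$ turns at rate $c$.

In the Klein coordinate $\zeta$, the normal direction $e^{i\varphi}$ turns monotonically through $2\pi$, and $\zeta'$ is a non-negative multiple of $ie^{i\varphi}$. So the curve bounds a convex set, possibly a segment or a point. By Gauss--Bonnet,
\[ \Psi:=\int_0^Tc\ge2\pi. \]
Intervals on which $c=0$ are geodesic sides. Intervals on which $c=1$ are corners, with exterior angle equal to the length of the interval. If the curve has positive length these angles are at most $\pi$, with equality only for a doubled segment.

We shall show that (\ref{chi}) with a closed $c$ forces $\Lambda\le\Lambda_*$.

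\subsection{The maximum principle.}
Fix a bound $l_0$ for the perimeter $\int(1-c)$. We maximise $\Lambda$ over all $T$, all closed $c$ obeying this bound, and all solutions of (\ref{chi}).

The equation for $\chi$ with $\Lambda=1$ describes $G^{-1}z_0$, so $\Psi\le2\pi+l_0$. Also $2\pi\Lambda\le\Lambda\Psi\le6\pi+l_0$. The equations are affine in $c$, so weak$^*$ compactness gives a maximiser. Suppose it has $\Lambda>3$. Its perimeter is then positive.

We apply Pontryagin's maximum principle with free terminal time \cite[Ch.~12]{AS}, treating $\Lambda$ as a constant state. The turning condition is locally constant, and so contributes no multiplier. Write $-Y_0$ for the costate of $\chi$, and $\nu\ge0$ for the multiplier of the perimeter constraint. The costate of $G$ is a linear form $X\mapsto\xi(GXG^{-1})$ on traceless matrices, with $\xi$ constant. Let $Z=(Z_0,Z_1,Z_2)$ be its values on $J,-B,-\Sigma$, and put $Y=Y_0(1,\cos\chi,\sin\chi)$. The adjoint equations are
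\begin{align*}
Y'&=\Lambda c\,(0,-Y_2,Y_1)-(1-c)(Y_2,0,Y_0),\\
Z'&=c\,(0,-Z_2,Z_1)-(1-c)(Z_2,0,Z_0).
\end{align*}
Both $Y$ and $Z$ are $T$-periodic, since $\chi(0)$ is free and $G(T)=-I$. Transversality in $\Lambda$ says that $\int cY_0$ is the non-negative multiplier of the objective. So $Y_0>0$ everywhere or $Y\equiv0$, and $(Y,Z,\nu)\ne0$.

The Hamiltonian is $-cV-(1-c)U$, where
\[
U=Z_1-Y_1+\nu,\qquad V=\Lambda Y_0-Z_0.
\]
It is maximal in $c$ and vanishes identically. Thus $U,V\ge0$, and $cV=(1-c)U=0$ almost everywhere. With $X=\Lambda Y_2-Z_2$ we compute
\begin{gather*}
U'=cX,\qquad V'=-(1-c)X,\\
X'=c\left((\Lambda^2-1)Y_1+\nu-U\right)-(1-c)V.
\end{gather*}
Where $V>0$ we have $c=0$ and $V''=V$. So the periodic function $V$ has no positive maximum, and $V\equiv0$.

The derivatives of $U$, $X$ and $Y_1$ are now bounded multiples of $c$. These are therefore Lipschitz functions of $\psi=\int c$, regarded as a point of $\IR/\Psi\mathbb Z$. The function $U\ge0$ is $C^2$ in $\psi$, with
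\begin{equation}\label{U}
U_\psi=X,\qquad U_{\psi\psi}=(\Lambda^2-1)Y_1+\nu-U.
\end{equation}
The curve moves only where $U=0$. At such points $X=0$ and $U_{\psi\psi}\ge0$, so
\begin{equation}\label{zeros}
Z=(\Lambda Y_0,\,Y_1-\nu,\,\Lambda Y_2),\qquad(\Lambda^2-1)Y_1+\nu\ge0.
\end{equation}
If $Y\equiv0$, then (\ref{zeros}) and nontriviality give $\nu>0$. By (\ref{U}), $U=\nu(1-\cos(\psi-\psi_0))$. This gives a corner of angle at least $2\pi$, which is impossible. Hence $Y_0>0$.

\subsection{The extremal curve is an equilateral triangle.}
The quantity $Z_0^2-Z_1^2-Z_2^2$ is constant. At a zero of $U$ it equals $\Lambda^2Y_1^2-(Y_1-\nu)^2$. This is a strictly increasing function of $Y_1$ on the range allowed by (\ref{zeros}). So $Y_1$ has the same value $y$ at all zeros of $U$.

If $y\le0$, then $\chi'\ge\Lambda c$ and $6\pi\ge\Lambda\Psi\ge2\pi\Lambda$, which is false. So $y>0$. By (\ref{U}) the zeros of $U$ in $\psi$ are then isolated. The curve is a polygon, with $N\ge2$ sides of positive length and exterior angles $2\gamma_j\in(0,\pi]$. On the sides, $\cos\chi>0$.

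At the $j$th corner the vector $(Z_1,Z_2)$ rotates through $2\gamma_j$, and $Z_1=y-\nu$ at both ends. Hence $Z_2=\Lambda Y_2$ takes opposite values at the two ends. So modulo $2\pi$, $\chi$ passes from $-\beta_j$ to $\beta_j$, for some $|\beta_j|<\pi/2$. We obtain
\begin{equation}\label{corner}
\Lambda\gamma_j=\beta_j+\pi m_j,\qquad(y-\nu)\sin\gamma_j=\Lambda y\tan\beta_j\cos\gamma_j,
\end{equation}
with integers $m_j$. Along the next side $\chi$ decreases from $\beta_j$ to $-\beta_{j+1}$, so $\beta_j+\beta_{j+1}>0$. Adding the increments of $\chi$ gives $\sum m_j=3$.

If $N=2$, then $\gamma_1=\gamma_2=\pi/2$. This gives $m_1=m_2$, which is impossible. So $N\ge3$ and $\gamma_j<\pi/2$, and
\[
\tan\beta_j=\varrho\tan\gamma_j,\qquad\varrho=\frac{y-\nu}{\Lambda y}<1.
\]
The $\beta_j$ all have the sign of $\varrho$, so they are positive, and $\beta_j<\gamma_j$. By (\ref{corner}) each $m_j\ge1$. Therefore $N=3$ and each $m_j=1$.

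Each $\gamma_j$ is now a zero in $(\pi/\Lambda,\,3\pi/2\Lambda)$ of the function
\[ \gamma\mapsto\Lambda\gamma-\pi-\arctan(\varrho\tan\gamma). \]
At a zero, its derivative is $\Lambda-\sin2\beta/\sin2\gamma$, where $\beta=\Lambda\gamma-\pi$. Put $\epsilon=\pi-2\beta\in(0,\pi)$. Then $2\gamma=(3\pi-\epsilon)/\Lambda$ lies strictly between $\epsilon/\Lambda$ and $\pi-\epsilon/\Lambda$. Hence
\[ \Lambda\sin2\gamma>\Lambda\sin(\epsilon/\Lambda)>\sin\epsilon=\sin2\beta. \]
The derivative is positive at every zero, so there is only one zero. Thus $\gamma_j=\gamma$ and $\beta_j=\beta$ for all $j$.

Integrating $\chi'=-\cos\chi$ from $\beta$ to $-\beta$ shows that each side has length $l$ with $\cosh(l/2)=1/\cos\beta$. An equilateral hyperbolic triangle with exterior angles $2\gamma$ has $\cosh(l/2)=1/(2\cos\gamma)$. We conclude that
\begin{equation}\label{final}
\cos\gamma=\tfrac12\cos\beta,\qquad\Lambda=\frac{\pi+\beta}{\gamma}\le\Lambda_*.
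\end{equation}
As $l_0$ was arbitrary, Lemma \ref{turn} follows. \hfill$\Box$

\section{Limit regimes; proof of Theorem \ref{Limit}}
\subsection{The case $p=p_*$.}
Let $\beta$ attain the maximum in (\ref{const}), and define $\gamma\in(\pi/3,\pi/2)$ by (\ref{final}). Let $c$ be the closed control of the equilateral triangle with exterior angles $2\gamma$. Let $A_1,A_2,A_3$ be its vertices, and put $\kappa=1/\alpha_*$.

With $\Lambda=\Lambda_*$, equation (\ref{chi}) has a solution which passes from $-\beta$ to $\beta+2\pi$ at each corner, and decreases by $2\beta$ along each side. The corresponding $|v|$ is constant at the corners, and $|v|^2\cos\chi$ is constant on the sides. So $v(T)=-v(0)$.

The functions $z=Gv$ and $n=G^{-T}\Sigma G^{-1}$ are constant on the sides. They are periodic Lipschitz functions of $\psi$, and they satisfy $nz_\psi=\kappa n_\psi z$. Moreover $z$ turns once around the origin, at a rate bounded below. So $x=e^{\kappa t}z(\psi)$ is a locally bi-Lipschitz parametrisation of $\IR^2\setminus\{0\}$.

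Define $H(x)=e^tn(\psi)$. This is homogeneous of degree $\alpha_*$ and locally Lipschitz away from $0$. The identity $H_tx_\psi=H_\psi x_t$ says that its rows are curl free. Hence $H=D^2u$ for some $u\in C^2(\IR^2)$.

Since $n$ is an outer normal to the triangle, $A_j:n\le0$ for each $j$, with equality at the current vertex. Thus $\max_jA_j:D^2u=0$. Finally, $D^3u$ is nonzero and homogeneous of degree $\alpha_*-1=-2/p_*$. So it is not in $L^{p_*}(B_1)$.

\subsection{The case $p\to\infty$.}
By \S2.6 we have $u\in W^{3,2}_{loc}(\Omega)$. Let $\mathcal Z_q$ be the set of points with no neighbourhood on which $D^3u\in L^q$. This set is closed in $\Omega$. By the first assertion of Lemma \ref{point}, it has no accumulation point in $\Omega$. This proves Theorem \ref{Limit}. \hfill$\Box$

\bigskip
\noindent{\bf Remark}: The extremal triangle has circumradius $r$ given by $\cosh r=\tan\gamma/\sqrt3$. If we centre it at $I$, each $A_j$ has eigenvalue ratio $e^{2r}\approx4.158$. So $p_*$ is the exact threshold in $\mF_K$ for every $K\ge4.16$. We have not determined the threshold for smaller $K$, nor whether $D^3u$ always lies locally in weak $L^{p_*}$ when $g=0$.

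\end{document}
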